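\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{deef}[thm]{Definition}
\newtheorem*{convention}{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Tors}{\mathrm{Tors}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\No}{\mathfrak{N}}
\newcommand{\Wa}{\mathcal{W}}
\newcommand{\Ge}{\mathcal{G}}
\newcommand{\Be}{\mathcal{B}}

\title{Fractional indices and scalar curvature on non-spin manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

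\begin{document}

\begin{abstract}
The $\hat A$-genus of a non-spin manifold is a fractional index, and it does not obstruct positive scalar curvature. We determine what it does obstruct. A Riemannian manifold is spin at scale $R$ if its balls of radius $R$ carry spin structures that agree on overlaps. There is a constant $R_n$ such that a closed oriented $n$-manifold which has scalar curvature at least $1$ and is spin at scale $R_n$ has vanishing $\hat A$-genus. A simply connected non-spin manifold of dimension at least five admits such a metric if and only if its $\hat A$-genus and the Stiefel-Whitney numbers generated by $w_2$ vanish. If the manifold is also spin$^c$, the $\hat A$-genus is the only obstruction.
\end{abstract}
\maketitle

\section*{Introduction}

On a spin manifold the $\hat A$-genus has two meanings. It is the index of the Dirac operator, and by the theorem of Lichnerowicz \cite{lich} it obstructs positive scalar curvature. Mathai-Melrose-Singer \cite{mms} recovered the first meaning on every oriented manifold: there the $\hat A$-genus is the fractional index of a projective Dirac operator. Deeley-Goffeng \cite{dg} then showed that fractional indices are invariants of geometric cycles for twisted $K$-homology. In that language, an oriented manifold together with the map classifying $w_2$ is a cycle for a torsion twist, and the $\hat A$-genus is its index.

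The second meaning appears to be lost. It survives when the universal cover is spin; see \cite{pennig} for a treatment using twisted $K$-theory. But $\C P^2$ has positive scalar curvature and $\hat A$-genus $-1/8$, and Gromov-Lawson \cite{gl} proved that every simply connected non-spin manifold of dimension at least five has a metric of positive scalar curvature.

The aim of this paper is to find the geometric property that the fractional index obstructs, and to classify the simply connected manifolds that have it. The projective Dirac operator only needs spin structures near the diagonal, so we ask how near is enough. We call a Riemannian manifold \emph{spin at scale $R$} if its balls of radius $R$ carry spin structures that are isomorphic on overlaps. Every closed oriented Riemannian manifold is spin at small scales, and it is spin at scales beyond its diameter only if it is spin.

Our first result is that the theorem of Lichnerowicz needs the spin condition only at the scale set by the curvature. For $n\geq 4$ there is a constant $R_n$ such that a closed oriented $n$-manifold with $\Sc\geq 1$ which is spin at scale $R_n$ has $\hat A(M)=0$ (see Theorem \ref{obstruction}). No assumption is made on volume, diameter, other curvatures or the universal cover. The same hypothesis forces the vanishing of the \emph{$w_2$-numbers}, that is, the Stiefel-Whitney numbers given by polynomials in $w_2$ and its iterated Steenrod squares.

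Our second result is that there are no further obstructions in the simply connected case. A closed simply connected non-spin manifold of dimension $n\geq 5$ has a metric with $\Sc\geq 1$ that is spin at scale $R_n$ if and only if its $\hat A$-genus and $w_2$-numbers vanish. It then has such metrics at every scale (see Theorem \ref{classification}). If the manifold is spin$^c$, for instance complex, the condition is simply $\hat A(M)=0$ (see Corollary \ref{spinc}). This is the non-spin counterpart of the theorem of Stolz \cite{stolz}, with the fractional index in place of the $\alpha$-invariant. As in his theorem, the main step is a bordism computation. We prove that the oriented bordism classes with vanishing $\hat A$-genus and $w_2$-numbers are generated by fibre bundles whose fibres are simply connected, spin and of positive scalar curvature (see Theorem \ref{ideal}).

Let us say what is taken from earlier work. The uniform constant $R_n$ rests on the stretching and width theorems of the recent preprints \cite{oaiwidth,oaispectral}, which we state as Theorem \ref{imported} and do not reprove. A version of the stretching method is applied to higher $\hat A$-genera in \cite{higher}, so its use in index theory is not an idea of the present paper. Twisting by bundles of small curvature goes back to Gromov-Lawson \cite{glspin}. What is added here is that the stretched metrics allow the twist $w_2$ itself to be absorbed by a projective bundle of small curvature, together with the converse and the bordism computation behind it. Our generators are modelled on those of Dold and Milnor \cite{dold,milnor}. We make no attempt to estimate $R_n$, and we prove the converse only for simply connected manifolds.

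The paper is organized as follows. In the first section we introduce spin structures at a scale and recall projective bundles. The vanishing theorem is proved in Section \ref{sectionobstruction}. Metrics are constructed in Section \ref{sectionmetrics}, and the bordism computation occupies Section \ref{sectionbordism}. The fifth section contains the classification and examples. Sections \ref{sectionmetrics} and \ref{sectionbordism} are independent of Section \ref{sectionobstruction}.

\section{Spin structures at a scale and projective bundles}

\begin{convention}
Manifolds are smooth and, except for bordisms and discs, closed. Balls are open. We write $\hat{\mathcal A}(M)$ for the total $\hat A$-class and $\hat A(M)$ for the genus. The lowest eigenvalue of $-4\Delta_g+\Sc_g$ is denoted by $\lambda(g)$, so $\lambda(g)\geq\min\Sc_g$.
\end{convention}

\subsection{Spin structures at a scale}

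\begin{deef}
\label{scale}
An oriented Riemannian manifold $M$ is \emph{spin at scale $R$} if every ball $B(x,R)$ can be given a spin structure in such a way that, for all $x,y\in M$, the two structures are isomorphic on $B(x,R)\cap B(y,R)$.
\end{deef}

The next two lemmas say that this holds, roughly, when $w_2$ comes from the geometry of $M$ at scale $R$. Recall that a partition of unity subordinate to a finite open cover defines a map to the nerve of the cover, which is unique up to homotopy.

\begin{lem}
\label{nerve}
Assume that $M$ is spin at scale $3r$. Let $(U_i)$ be a finite open cover with $U_i\subseteq B(x_i,r)$, and let $u:M\to Y$ be the map to its nerve. Then $w_2(M)\in u^*H^2(Y;\Z/2)$.
\end{lem}

\begin{proof}
Let $P_i$ be the spin structure on $B(x_i,3r)$. If $U_i\cap U_j\neq\emptyset$, the connected set $B(x_i,r)\cup B(x_j,r)$ lies in one component $C_{ij}$ of $B(x_i,3r)\cap B(x_j,3r)$. Choose isomorphisms $\phi_{ij}:P_j\to P_i$ over $C_{ij}$, with $\phi_{ii}=\mathrm{id}$ and $\phi_{ji}=\phi_{ij}^{-1}$.

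Suppose that $U_i\cap U_j\cap U_k\neq\emptyset$. The ball $B(x_i,r)$ is connected, lies in $B(x_j,3r)\cap B(x_k,3r)$ and meets $C_{jk}$. It therefore lies in $C_{jk}$, as well as in $C_{ij}$ and $C_{ki}$. Hence $\phi_{ij}\phi_{jk}\phi_{ki}$ is a constant sign on this ball. These signs form a simplicial cocycle on $Y$. Its pullback is the obstruction to gluing the $P_i$, which is $w_2(M)$.
\end{proof}

\begin{lem}
\label{short}
Let $L$ be a Riemannian manifold, $\delta>0$ a number smaller than its convexity radius and $\omega\in H^2(L;\Z/2)$. If $f:M\to L$ is $\delta/R$-Lipschitz and $f^*\omega=w_2(M)$, then $M$ is spin at scale $R$.
\end{lem}

\begin{proof}
Spin structures on an open set $U\subseteq M$ correspond to homotopy classes of null-homotopies of $U\to BSO\to K(\Z/2,2)$. Fix a homotopy on $M$ between this map and $\omega\circ f$. The map $\omega$ has a unique class of null-homotopies on each $\delta$-ball of $L$, and on each non-empty intersection of two such balls, since these sets are contractible. As $f(B(x,R))\subseteq B(f(x),\delta)$, pulling back gives the required spin structures.
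\end{proof}

\subsection{Projective bundles and the fractional index}

By a \emph{projective bundle} of rank $k$ we mean a principal $U(k)/\{\pm1\}$-bundle $P$. Its \emph{twist} is the obstruction in $H^2(\,\cdot\,;\Z/2)$ to lifting $P$ to $U(k)$. This is the special case of the projective bundles of \cite{dg,mms} that we need. The curvature $F$ of a connection on $P$ takes values in $\mathfrak u(k)$, and it defines a Chern character $\ch(P)=k+\cdots$ in real cohomology. The tensor product with a complex vector bundle $V$ has the same twist as $P$, and $\ch(P\otimes V)=\ch(P)\ch(V)$.

\begin{lem}
\label{serre}
Every class $\omega\in H^2(L;\Z/2)$ on a manifold $L$ is the twist of a projective bundle.
\end{lem}

\begin{proof}
By Serre's theorem \cite{grothen}, the integral Bockstein of $\omega$ is the Dixmier-Douady class of a principal $PU(k)$-bundle. Lift its transition functions on a good cover to $g_{ij}\in U(k)$. The $U(1)$-valued cocycle $g_{ij}g_{jk}g_{ki}$ is cohomologous to a $\{\pm1\}$-valued cocycle representing $\omega$. After multiplying the $g_{ij}$ by $U(1)$-valued functions the two are equal, and we reduce modulo $\pm1$.
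\end{proof}

Let $M$ be oriented of even dimension $n$, and let $P$ be a projective bundle with connection and with twist $w_2(M)$. The product of $P$ with the frame bundle lifts to a principal $(Spin(n)\times U(k))/\{\pm1\}$-bundle. The associated bundle of twisted spinors is a Clifford module. By \cite[Theorems 3.52 and 4.3]{bgv}, its Dirac operator satisfies
\begin{equation}
\label{dirac}
D_P^2=\nabla^*\nabla+\tfrac14\Sc+c(F),\qquad \mathrm{ind}\,D_P=\langle\hat{\mathcal A}(M)\ch(P),[M]\rangle,
\end{equation}
where $|c(F)|\leq n^2|F|$. If $P$ were flat, the index would be $k$ times the fractional index $\hat A(M)$. The next proposition says that almost flat bundles suffice.

\begin{prop}
\label{almostflat}
Let $M$ be oriented, $L$ a Riemannian manifold and $f:M\to L$ a map with $w_2(M)\in f^*H^2(L;\Z/2)$. Assume that there is a $c>0$ such that for every $\epsilon>0$ there are a metric $h$ on $M$ with $\lambda(h)\geq c$ and a smooth map $f_\epsilon\simeq f$ with $|\rd f_\epsilon|_h\leq\epsilon$. Then
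\[\langle\hat{\mathcal A}(M)f^*x,[M]\rangle=0\quad\mbox{for all }x\in H^*(L;\R).\]
\end{prop}

\begin{proof}
If $\dim M$ is odd, we pass to $M\times S^1\to L\times S^1$ with the metric $h+\epsilon^{-2}\rd\theta^2$, which has the same value of $\lambda$. So assume that $\dim M$ is even. Write $w_2(M)=f^*\omega$. Choose a projective bundle $P$ on $L$ with twist $\omega$ and a vector bundle $V$ on $L$, both with connections.

The bundle $f_\epsilon^*(P\otimes V)$ has twist $w_2(M)$, and its curvature is $O(\epsilon^2)$ with respect to $h$. If $\psi$ is in the kernel of its Dirac operator, then \eqref{dirac} and Kato's inequality give
\[0\geq\int_M\Big(\big|\rd|\psi|\big|^2+\tfrac14\Sc_h|\psi|^2-C\epsilon^2|\psi|^2\Big)\geq\Big(\frac c4-C\epsilon^2\Big)\|\psi\|^2,\]
with $C$ independent of $\epsilon$ and $h$. Hence the index vanishes for small $\epsilon$. This proves the claim for $x=\ch(P)\ch(V)$. These classes span $H^{even}(L;\R)$, because $\ch(P)$ is invertible. Classes of odd degree contribute nothing.
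\end{proof}

\section{The obstruction}
\label{sectionobstruction}

\subsection{Stretching the metric}

We use the following two results.

\begin{thm}[\cite{oaiwidth,oaispectral}]
\label{imported}
For $n\geq4$ there are constants $C_n,D_n>0$ such that the following holds for every closed connected Riemannian $n$-manifold $(M,g)$ with $\lambda(g)\geq1$.
\begin{enumerate}
\item There is a continuous map from $M$ to a simplicial complex of dimension at most $n-2$ whose fibres have diameter at most $C_n$.
\item Let $x_1,\ldots,x_N$ be a maximal $D_n$-separated set. Put $A_i=\overline B(x_i,D_n)$ and $B_i=M\setminus B(x_i,2D_n)$, and assume that every $B_i$ is non-empty. For every $\ell>0$ there are a smooth metric $h\geq g$ and a smooth function $t$ such that
\[\mathrm{dist}_h(A_i,B_i)>\ell\quad\mbox{for all }i,\qquad \Sc_h+2\Delta_ht-|\rd t|_h^2\geq\tfrac25.\]
\end{enumerate}
\end{thm}

Part (1) is \cite[Theorem 1.1]{oaispectral}. Part (2) is the construction by which that theorem is proved: it supplies the hypotheses of the partition theorem in \cite[Section 2]{oaispectral}, with arbitrarily prescribed separations; see also \cite[Section 1.2]{oaispectral}. For $\Sc_g\geq1$ the results go back to \cite{oaiwidth}.

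The inequality in part (2) implies that $\lambda(h)\geq2/5$. Indeed, for any function $\phi$,
\[\int_M(2\Delta t-|\rd t|^2)\phi^2=\int_M\big(-4\phi\langle\rd\phi,\rd t\rangle-|\rd t|^2\phi^2\big)\leq4\int_M|\rd\phi|^2.\]

\subsection{The vanishing theorem}

\begin{prop}
\label{higherprop}
Let $(M,g)$ be connected and oriented, with $n=\dim M\geq4$ and $\lambda(g)\geq1$. Let $u:M\to Y$ be a map to a finite simplicial complex that sends each ball of radius $2D_n$ into the open star of a vertex. If $w_2(M)\in u^*H^2(Y;\Z/2)$, then
\[\langle\hat{\mathcal A}(M)u^*x,[M]\rangle=0\quad\mbox{for all }x\in H^*(Y;\Q).\]
\end{prop}

\begin{proof}
Realize $Y$ in a Euclidean space with unit vectors as vertices. Doubling a neighborhood of $Y$ gives a closed manifold $L$ that retracts onto $Y$. We give $L$ a metric that is Euclidean near $Y$. All cohomology classes on $Y$ extend to $L$, so it suffices to verify the hypothesis of Proposition \ref{almostflat} for $u:M\to L$.

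If some $B_i$ in Theorem \ref{imported} is empty, then $u$ is null-homotopic, and we take $h=g$ and a constant map. Otherwise, fix $\ell$ and let $h$ be as in part (2). Choose smooth functions $f_i:M\to[0,1]$ which equal $1$ on $A_i$, vanish on $B_i$ and satisfy $|\rd f_i|_h\leq2/\ell$. Since the $A_i$ cover $M$, we have $\sum_jf_j\geq1$. Choose vertices $v_i$ such that $u(B(x_i,2D_n))$ lies in the open star of $v_i$, and set
\[u_\ell:=\frac{\sum_if_iv_i}{\sum_jf_j}.\]
If $f_i(p)>0$, then $v_i$ is a vertex of the smallest simplex containing $u(p)$. Thus $u_\ell$ takes values in $Y$ and is linearly homotopic to $u$. Moreover $|\rd u_\ell|_h\leq2N(N+1)/\ell$, where $N$ does not depend on $\ell$. Since $\lambda(h)\geq2/5$, the hypothesis of Proposition \ref{almostflat} holds.
\end{proof}

\begin{deef}
A \emph{$w_2$-number} of an oriented manifold $M$ is a number $\langle p,[M]\rangle\in\Z/2$, where $p$ is a polynomial in $w_2(M)$ and its iterated Steenrod squares.
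\end{deef}

These numbers vanish precisely when the map $w_2:M\to K(\Z/2,2)$ kills the mod $2$ fundamental class. We set
\[R_n:=3\big(\max(2D_n,C_n)+1\big).\]

\begin{thm}
\label{obstruction}
Let $(M,g)$ be a closed oriented Riemannian manifold of dimension $n\geq4$ with $\Sc_g\geq1$, or more generally with $\lambda(g)\geq1$. If $M$ is spin at scale $R_n$, then $\hat A(M)=0$ and all $w_2$-numbers of $M$ vanish.
\end{thm}

\begin{proof}
We may assume that $M$ is connected. Put $r=R_n/3$, and choose finitely many points $y_j$ such that the balls $B(y_j,1)$ cover $M$. Let $u:M\to Y$ be the map to the nerve of the cover $(B(y_j,r))$ given by normalizing the functions $\max(0,r-d(\cdot,y_j))$. The preimage of the $j$th open star is $B(y_j,r)$, and each ball of radius $2D_n$ lies in one of these sets. By Lemma \ref{nerve}, $w_2(M)$ is pulled back from $Y$. Proposition \ref{higherprop} with $x=1$ gives $\hat A(M)=0$.

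Next take the map of Theorem \ref{imported}(1). Since $M$ is compact, we can assume that its target is finite, and subdivided so finely that the preimages of the open stars have diameter less than $C_n+1\leq r$. These preimages form a cover whose nerve has dimension at most $n-2$. By Lemma \ref{nerve}, $w_2(M)$ is pulled back from that nerve. Hence so is every polynomial in its iterated Steenrod squares, and those of degree $n$ vanish.
\end{proof}

\section{Constructing metrics}
\label{sectionmetrics}

\begin{deef}[Large pairs]
Let $f:M\to L$ be a map to a Riemannian manifold. The pair $(M,f)$ is \emph{large} if for every $\epsilon>0$ there are a metric on $M$ with $\Sc>1$ and a smooth map $f_\epsilon\simeq f$ with $|\rd f_\epsilon|\leq\epsilon$.
\end{deef}

\subsection{Admissible bundles}

\begin{deef}[Admissible bundles]
A fibre bundle $\pi:E\to B$ of closed manifolds is \emph{admissible} if its fibre is a simply connected spin manifold with a metric of positive scalar curvature, and its structure group is the isometry group of that metric.
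\end{deef}

The base need not be orientable and may be a point. Examples of fibres are $\HP^m$ and $\C P^{l-1}$ with $l$ even. We write $\Omega_*$ and $\No_*$ for the oriented and unoriented bordism rings. Let $J_*\subseteq\Omega_*$ be the subgroup generated by the oriented total spaces of admissible bundles, and $\Ge_*\subseteq\No_*$ the subgroup generated by all their total spaces. Both are ideals.

\begin{lem}
\label{admissible}
Let $\pi:E\to B$ be admissible.
\begin{enumerate}
\item The classes $w_1(E)$ and $w_2(E)$ are pulled back from $B$.
\item For any map $f:B\to L$, the pair $(E,f\circ\pi)$ is large.
\item If $E$ is oriented, its $\hat A$-genus and $w_2$-numbers vanish.
\end{enumerate}
\end{lem}

\begin{proof}
The fibre $F$ is simply connected, so $\pi^*$ is an isomorphism on $H^1$, and $H^2(B)\to H^2(E)\to H^2(F)$ is exact. Since $w_2(E)|_F=w_2(F)=0$, part (1) follows.

For (2), take $f$ smooth and choose a metric on $B$ with $|\rd f|\leq\epsilon$. A connection gives a Riemannian submersion $E\to B$ with totally geodesic fibres. If the fibres are scaled by $s$, O'Neill's formula gives $\Sc=s^{-2}\Sc_F+O(1)$. This exceeds $1$ for small $s$.

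The $w_2$-numbers vanish by (1), since $\dim B<\dim E$. The $\hat A$-genus vanishes by (2), applied to the identity of $B$, and Proposition \ref{almostflat}.
\end{proof}

\subsection{Surgery}

\begin{lem}
\label{surgery}
Let $W$ be the trace of a surgery of codimension $q\geq3$ from $M_0$ to $M_1$, and let $f:W\to L$ be a map. If $(M_0,f|_{M_0})$ is large, then so is $(M_1,f|_{M_1})$.
\end{lem}

\begin{proof}
We follow the construction of Gromov-Lawson and keep track of the map. Fix $\epsilon$ and a metric $g$ on $M_0$ with $\Sc_g>1$ for which, after a homotopy of $f$, we have $|\rd f|\leq\epsilon$ on $M_0$. Let $S\subseteq M_0$ be the surgery sphere, $\rho:N_\delta=S\times D^q(\delta)\to S$ its tubular neighborhood of radius $\delta$, and $D\subseteq W$ the core disc of the handle.

For small $\delta_0$, there is a smooth $3$-Lipschitz self-map of $M_0$, homotopic to the identity relative to $S$, which equals $\rho$ on $N_{\delta_0}$. After a further homotopy we can therefore assume that $|\rd f|\leq3\epsilon$ on $M_0$ and $f=f\circ\rho$ on $N_{\delta_0}$, with $f|_S$ unchanged. We also arrange that $f|_D$ is smooth and independent of the normal coordinate on a collar of $S$. Take a metric on $D$ that equals $g|_S+\rd s^2$ on this collar. Add $\chi\epsilon^{-2}f^*g_L$ to it, where the cutoff $\chi$ is $0$ near $S$ and $1$ outside the collar. The resulting metric $g_D$ is a product near $S$, and $|\rd f|\leq\epsilon$ on $D$.

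For arbitrarily small $\delta$, the construction of \cite[Theorem A]{gl} and \cite[Theorem 3.1]{rs} gives a hypersurface $\hat M\subseteq M_0\times[0,\infty)$ with $\Sc>1$. It agrees with $M_0\times\{0\}$ outside $N_{\delta_0}$ and ends in a cylinder $\partial N_\delta\times[a,\infty)$. These references treat the lower bound $0$, but $\Sc_g$ enters their estimate only as an additive term, so the construction preserves any strict lower bound; compare \cite{bd}. The projection $\hat M\to M_0$ is $1$-Lipschitz.

On $\partial N_\delta=S\times S^{q-1}$, consider the convex combinations of the induced metric and the product metric $g|_S+\delta^2g_{S^{q-1}}$. After rescaling by $\delta^{-2}$, they converge locally smoothly, as $\delta\to0$, to the product of a Euclidean space with the unit sphere. So for small $\delta$ they all have $\Sc>2$, and they all make $\rho$ a $2$-Lipschitz map. Traversing this path slowly gives a cylinder with $\Sc>1$ which joins $\hat M$ to the product metric. We cap it off by $(D\times S^{q-1},g_D+\delta^2g_{S^{q-1}})$. This has $\Sc>1$ for small $\delta$, since $g_D$ was chosen before $\delta$.

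We have obtained a metric on $M_1$ with $\Sc>1$. The projections of the three pieces to $M_0$, $S$ and $D$ combine to a map $M_1\to M_0\cup D$ that is homotopic in $W$ to the inclusion. Its composite with $f$ is smooth and has differential of norm at most $3\epsilon$.
\end{proof}

\begin{prop}
\label{existence}
Let $M$ be a simply connected non-spin manifold of dimension $n\geq5$ with $[M]\in J_n$. For every $R$, there is a metric on $M$ with $\Sc>1$ that is spin at scale $R$.
\end{prop}

\begin{proof}
Let $W$ be an oriented bordism to $M$ from a non-empty disjoint union $E$ of admissible bundles. By surgery in the interior we make $W$ simply connected and $w_2:\pi_2(W)\to\Z/2$ injective, as in \cite[Theorem C]{gl}. Since $M$ is simply connected and not spin, the pair $(W,M)$ is then $2$-connected. By \cite{wallconn}, $W$ has a handle decomposition relative to $M$ with no handles of index at most $2$. So $M$ is obtained from $E$ by surgeries of codimension at least $3$ whose traces make up $W$.

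Let $K$ be a finite $(n+2)$-skeleton of $K(\Z/2,2)$, and let $L$ be a closed Riemannian manifold that retracts onto $K$. Let $f:W\to K\subseteq L$ classify $w_2(W)$. By Lemma \ref{admissible}(1), $f|_E$ factors up to homotopy through the bases of the bundles. Hence $(E,f|_E)$ is large by Lemma \ref{admissible}(2), and $(M,f|_M)$ is large by Lemma \ref{surgery}. Now apply Lemma \ref{short}.
\end{proof}

\section{The bordism ideal of admissible bundles}
\label{sectionbordism}

In this section we compute $J_*$. Let $s_k\in H^k(BO;\Z/2)$ be the $k$th power sum of the Stiefel-Whitney roots, and let $a(k)$ be the number of ones in the binary expansion of $k$. We use the following facts from \cite{wall,stong}.

\begin{enumerate}
\item[(W1)] The ring $\No_*$ is polynomial on classes $z_k$ with $k\geq2$ and $k\neq2^r-1$, and a class of degree $k$ is indecomposable if and only if its $s_k$-number is non-zero. Let $\Wa\subseteq\No_*$ be the subring of classes whose Stiefel-Whitney numbers divisible by $w_1^2$ vanish. The generators can be chosen so that $z_{2^r}=[\R P^{2^r}]$ and
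\[\Wa=\F[\,z_k,\ z_{2^r}^2\ :\ k\mbox{ not a power of }2,\ r\geq1\,].\]
\item[(W2)] The map $\Omega_*\to\No_*$ has kernel $2\Omega_*$ and image in $\Wa$. Taking a hypersurface dual to $w_1$ defines a homomorphism $\partial:\No_{n+1}\to\Omega_n$. It vanishes on oriented classes, and $\partial\Wa$ is the torsion subgroup $\Tors$ of $\Omega_*$.
\item[(W3)] The ring $(\Omega_*/\Tors)\otimes\Z/2$ is polynomial on any classes $x_m\in\Omega_{4m}$, $m\geq1$, whose Pontryagin power sum numbers are odd. The map $\Omega^{Spin}_*\to\Omega_*$ is an isomorphism after inverting $2$.
\end{enumerate}

By Lemma \ref{admissible}(1), a hypersurface dual to $w_1$ in an admissible bundle can be taken to be the restriction of the bundle to a hypersurface in the base. Hence
\begin{equation}
\label{boundary}
\partial\Ge_*\subseteq J_*.
\end{equation}

\subsection{Generators}

Let $j\geq1$ be neither of the form $2^r$ nor of the form $2^r-1$. Write $j+1=i+l$, where $l$ is a power of $2$ and $2\leq i<l$. Then $\binom{j+1}{i}$ is odd. Let
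\[H_j:=\Big\{([x],[y])\in\C P^i\times\C P^l:\ \sum_{t=0}^ix_ty_t=0\Big\}\]
be the Milnor hypersurface of complex dimension $j$. It is a $\C P^{l-1}$-bundle over $\C P^i$ with $l$ even, so it is admissible. Its Chern power sum number is $-\binom{j+1}{i}$. Its class in $\No_*$ is the square of the class of its real locus, which is indecomposable \cite{milnor}.

The \emph{length} of a monomial in the $z_k$ is its number of factors.

\begin{lem}
\label{generators}
Let $k\geq2$ with $k\neq2^r-1$. The ideal $\Ge_*\cap\Wa$ of $\Wa$ contains a class of the form
\begin{enumerate}
\item $z_k^4$, if $a(k)=1$;
\item $z_k^2+(\mbox{monomials of length greater than }2)$, if $a(k)=2$;
\item $z_k+(\mbox{monomials of length greater than }1)$, if $a(k)\geq3$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) take $[\HP^k]=[\R P^k]^4$, and for (2) take $[H_k]$.

For (3), write $k=2^e(2m+1)$, and put $\mu=2^e$ and $j=2^em$, so that $k=\mu+2j$. Since $a(m)\geq2$, the integer $j$ is not a power of $2$. It is not of the form $2^r-1$ either, because then $e=0$ and $k=2^{r+1}-1$. So $H_j$ is defined. Consider the $k$-manifold
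\[E:=(S^\mu\times H_j)/(\Z/2)\ \subseteq\ Q:=(S^\mu\times\C P^i\times\C P^l)/(\Z/2),\]
where $\Z/2$ acts by the antipodal map and complex conjugation. It is an admissible $\C P^{l-1}$-bundle over the Dold manifold $(S^\mu\times\C P^i)/(\Z/2)$. We claim that $s_k[E]=1$.

The line bundles $\mathcal O(1,0)$, $\mathcal O(0,1)$ and $\mathcal O(1,1)$, with their conjugations, descend to real plane bundles $V_x$, $V_y$ and $V_{x+y}$ on $Q$. All three have $w_1=c$, the class of the double cover, and their second Stiefel-Whitney classes are $x$, $y$ and $x+y$. We have
\[H^*(Q;\Z/2)=\F[c,x,y]/(c^{\mu+1},x^{i+1},y^{l+1}).\]
Up to trivial bundles and copies of the line bundle with $w_1=c$, the tangent bundle of $Q$ is $(i+1)V_x+(l+1)V_y$. That line bundle has $s_k=c^k=0$. The submanifold $E$ is the transverse zero set of a section of $V_{x+y}$.

For a plane bundle with $w_1=c$ and $w_2=d$, the class $s_{2m+1}$ is $cd^m$ plus terms divisible by $c^3$. Hence $s_k=s_{2m+1}^{\mu}\equiv c^\mu d^j$ modulo $c^{\mu+1}$. Since $j>l>i$, we have $x^j=y^j=0$, and so
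\[s_k[E]=\langle c^\mu(x+y)^{j+1},[Q]\rangle=\binom{j+1}{i}=1.\]

It remains to move $E$ into $\Wa$. The class $v=w_1(E)$ is pulled back from the base $B$. Let $\xi$ generate $H^1(\R P^1;\Z/2)$, and let $E'$ be the pullback of $E$ to a hypersurface in $B\times\R P^1$ dual to $v+\xi$. It is admissible and $w_1(E')=\xi$, so $[E']\in\Ge_*\cap\Wa$. Since $v^k=0$ on $B$,
\[s_k[E']=\big\langle(v+\xi)\big(s_k(E)+(v+\xi)^k\big),[E\times\R P^1]\big\rangle=s_k[E]=1.\qedhere\]
\end{proof}

\subsection{The computation modulo two}

Consider the polynomial ring
\[\Be:=\F[\,q,\ s_6,\ s_5,\ s_9,\ s_{17},\ldots,s_{2^b+1},\ldots],\]
whose generators we interpret as characteristic classes, with $q=w_2^2$. We have
\[s_3=w_1^3+\Sq^1w_2,\qquad s_6=s_3^2,\qquad s_{2^{b+1}+1}=\Sq^{2^b}s_{2^b+1}\quad(b\geq1).\]
So the elements of $\Be$ are polynomials in iterated Steenrod squares of $w_1$ and $w_2$. On oriented manifolds they give $w_2$-numbers.

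Make $\Be$ a Hopf algebra by declaring the generators primitive, and let $\Be^\vee$ be the graded dual algebra. Characteristic numbers define a linear map
\[\varphi:\Wa\to\Be^\vee.\]
It is a ring homomorphism. Indeed, the $s_k$ are additive under Whitney sums, and $q$ is additive up to the term $w_1^2\otimes w_1^2$, which does not contribute on $\Wa$.

\begin{prop}
\label{kernel}
The map $\varphi$ is surjective, and its kernel is $\Ge_*\cap\Wa$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the set of integers $k\geq4$ with $a(k)\leq2$. The primitives of $\Be$ are spanned by the $2^r$th powers of its generators. There is exactly one such power in each degree $k\in\Sigma$, namely $s_k$ if $a(k)=2$ and $q^{k/4}$ if $a(k)=1$. The first is non-zero on $z_k$, and the second is non-zero on $z_{k/2}^2=[\C P^{k/2}]$. The indecomposables of $\Be^\vee$ are dual to the primitives of $\Be$, so $\varphi$ is surjective. The Poincar\'e series of $\Be^\vee$ is $\prod_{k\in\Sigma}(1+t^k)$.

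By Lemma \ref{admissible}(1), the classes in $\Be$ of an admissible bundle are pulled back from its base. So $\varphi$ vanishes on $\Ge_*\cap\Wa$.

By (W1), $\Wa$ has a basis of monomials in the $z_k$. Call such a monomial \emph{reduced} if it is a product of distinct factors, each of which is some $z_k$ with $a(k)=2$ or some $z_k^2$ with $a(k)=1$. A basis monomial that is not reduced is the product of a basis monomial with one of the leading terms in Lemma \ref{generators}. It is therefore congruent modulo $\Ge_*\cap\Wa$ to a sum of longer basis monomials. Length is bounded in each degree, so the reduced monomials span $\Wa/(\Ge_*\cap\Wa)$. Their generating function is also $\prod_{k\in\Sigma}(1+t^k)$. Hence the surjection $\Wa/(\Ge_*\cap\Wa)\to\Be^\vee$ is an isomorphism.
\end{proof}

\begin{lem}
\label{torsion}
A torsion class in $\Omega_*$ whose $w_2$-numbers vanish lies in $J_*$.
\end{lem}

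\begin{proof}
The operation $\Sq^1$ acts on $\Be$ as the derivation with
\[\Sq^1q=\Sq^1s_6=0,\qquad\Sq^1s_5=s_6,\qquad\Sq^1s_{2^{b+1}+1}=s_{2^b+1}^2\quad(b\geq2).\]
This makes $\Be$ the Koszul complex of the regular sequence $s_6,s_5^2,s_9^2,\ldots$ in $\F[q,s_6,s_5^2,s_9^2,\ldots]$. Its cohomology is $\F[q]$. Let $\delta$ be the transposed differential on $\Be^\vee$. Its homology is $\F$ in each degree $4k$, where it is detected by $q^k$, and zero in other degrees.

Let $V\subseteq M$ be dual to $w_1$, so that $TV$ is stably $TM-\det TM$. Then $w_2(V)=w_2(M)|_V$ and $s_k(V)=(s_k+w_1^k)(M)|_V$. For $[M]\in\Wa$ and $b\in\Be$, Wu's formula therefore gives
\[b[V]=(w_1b)[M]=(\Sq^1b)[M].\]
That is, $\varphi\partial=\delta\varphi$. In particular $\varphi[\C P^{2k}]$ is a cycle. Since $q^k[\C P^{2k}]=1$, every homology class of $\delta$ is represented by the image of an oriented class.

Now let $x$ be a torsion class with vanishing $w_2$-numbers. By (W2), $x=\partial w$ with $w\in\Wa$, and $\delta\varphi(w)=\varphi(x)=0$. Since $\varphi$ is surjective, there are $y\in\Omega_*$ and $w'\in\Wa$ with
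\[\varphi(w)=\varphi(y)+\delta\varphi(w')=\varphi(y+\partial w').\]
By Proposition \ref{kernel}, the class $w+y+\partial w'$ lies in $\Ge_*$. As $\partial$ vanishes on oriented classes, \eqref{boundary} gives $x=\partial(w+y+\partial w')\in J_*$.
\end{proof}

\subsection{The integral computation}

\begin{thm}
\label{ideal}
For $n\geq5$, a class in $\Omega_n$ lies in $J_n$ if and only if its $\hat A$-genus and $w_2$-numbers vanish.
\end{thm}

\begin{proof}
One direction is Lemma \ref{admissible}(3). For the other, let $x\in\Omega_n$ have vanishing $\hat A$-genus and $w_2$-numbers. We show that $J_n$ contains both an odd multiple of $x$ and $2^Nx$ for some $N$.

In (W3), take $x_m=[\C P^{2m}]$ if $m$ is a power of $2$, and $x_m=[H_{2m}]\in J_*$ otherwise. The class $[\HP^{2m}]-[\C P^{2m}]^2$ vanishes in $\No_*$, so it lies in $2\Omega_*$. It follows that $\big(\Omega_*/(J_*+\Tors)\big)\otimes\Z/2$ is spanned by the products of distinct classes $[\C P^{2^r}]$, $r\geq1$. There is one such product in each degree divisible by $4$. Hence the finitely generated $\Z_{(2)}$-module
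\[\big(\Omega_n/(J_n+\Tors)\big)\otimes\Z_{(2)}\]
is cyclic if $4\mid n$, and zero otherwise. In the first case $\hat A$ is a non-zero homomorphism from this module to $\Q$, because $\hat A(\C P^2)\neq0$. It is therefore injective.

So $dx=j+\tau$ with $d$ odd, $j\in J_n$ and $\tau$ torsion. The $w_2$-numbers of $\tau$ vanish, since those of $x$ and $j$ do. By Lemma \ref{torsion}, $\tau\in J_n$, and thus $dx\in J_n$.

By (W3), some multiple $2^Nx$ is represented by a spin manifold. Its $\hat A$-genus is zero, so after one more doubling its $\alpha$-invariant in $KO_n(pt)$ is zero. By surgery we can take it to be simply connected. By Stolz's theorem \cite{stolz}, a simply connected spin manifold of dimension at least five with $\alpha=0$ has a metric of positive scalar curvature. It is therefore an admissible bundle over a point, and $2^Nx\in J_n$.
\end{proof}

\section{The classification}

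\subsection{Simply connected manifolds}

\begin{thm}
\label{classification}
Let $M$ be a closed simply connected non-spin manifold of dimension $n\geq5$. The following are equivalent.
\begin{enumerate}
\item $M$ has a metric with $\Sc\geq1$ that is spin at scale $R_n$.
\item For every $R$, $M$ has a metric with $\Sc\geq1$ that is spin at scale $R$.
\item The $\hat A$-genus and all $w_2$-numbers of $M$ vanish.
\item $M$ is oriented bordant to a disjoint union of admissible bundles.
\end{enumerate}
\end{thm}

\begin{proof}
The implication $(1)\Rightarrow(3)$ is Theorem \ref{obstruction}, $(3)\Rightarrow(4)$ is Theorem \ref{ideal}, and $(4)\Rightarrow(2)$ is Proposition \ref{existence}. Finally, (1) is a special case of (2).
\end{proof}

The $w_2$-numbers of $M\#M$ always vanish. So $\hat A(M)=0$ if and only if $M\#M$ satisfies these conditions. For spin$^c$ manifolds no doubling is needed.

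\begin{cor}
\label{spinc}
Let $M$ be as in Theorem \ref{classification}, and assume that $M$ is spin$^c$. Then $M$ has a metric with $\Sc\geq1$ that is spin at scale $R_n$ if and only if $\hat A(M)=0$.
\end{cor}

\begin{proof}
We must show that $\hat A(M)=0$ forces the $w_2$-numbers to vanish. Let $c$ be an integral lift of $w_2$. Iterated Steenrod squares of the reduction of $c$ are polynomials in it. So the only number to consider is $c^m[M]$ modulo $2$, where $n=2m$. The polynomial
\[p(t):=\big\langle e^{(t+1/2)c}\hat{\mathcal A}(M),[M]\big\rangle\]
takes integer values at integers, these values being indices of spin$^c$ Dirac operators. Hence $p(t)=\sum_{j=0}^ma_j\binom tj$ with $a_j\in\Z$ and $a_m=c^m[M]$. The $2$-adic valuation of $\binom{-1/2}{j}$ is $-j-v_2(j!)$, which is strictly decreasing in $j$. If $a_m$ were odd, we would therefore have $\hat A(M)=p(-1/2)\neq0$.
\end{proof}

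\subsection{Examples}

The spaces $\C P^{2k}$ have positive scalar curvature and non-zero $\hat A$-genus. So no metric on them with $\Sc\geq1$ is spin at scale $R_{4k}$. The Wu manifold $SU(3)/SO(3)$ has zero $\hat A$-genus but $w_2\Sq^1w_2\neq0$, so the $w_2$-numbers cannot be left out of Theorem \ref{classification}. On the other hand $\Omega_6=\Omega_7=0$, so every simply connected non-spin manifold of dimension six or seven has metrics with $\Sc\geq1$ that are spin at any given scale.

\begin{remark}
In dimension four, Theorem \ref{obstruction} says that the signature vanishes. The manifold $\C P^2\#\overline{\C P^2}$ is an admissible $S^2$-bundle over $S^2$. By the argument of Proposition \ref{existence}, connected sums of copies of it have metrics with $\Sc\geq1$ that are spin at any given scale. By Freedman's theorem, every smooth simply connected non-spin four-manifold of signature zero is homeomorphic to such a sum. So the classification holds in dimension four up to homeomorphism.
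\end{remark}

\begin{remark}
It is not enough in Theorem \ref{obstruction} to assume that each ball is spin. Let $X$ be the disc bundle over $S^2$ with Euler number $-2$. It is spin, and it has a metric with $\Sc\geq1$ which is a product near a round boundary $\R P^3$. To see this, take a connection metric with small torpedo fibres, pass slowly through Berger metrics, and rescale. Join two equally oriented copies of $X$ by a cylinder $\R P^3\times[0,T]$, using an orientation reversing isometry at one end. The result has $\Sc\geq1$, signature $-2$ and $\hat A$-genus $1/4$. For $T>2R$, every ball of radius $R$ lies in one of the two spin pieces formed by a copy of $X$ and the cylinder. The two pieces induce different spin structures on $\R P^3$, and this is what Definition \ref{scale} excludes.
\end{remark}

\end{document}
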